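\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\fW}{{}^{f}W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf Finite presentation of simple affine vertex algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

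\begin{abstract}
In this paper we prove that for every simple Lie algebra $\g$ and every level $k$, the maximal graded ideal of the universal affine vertex algebra $V^{k}(\g)$ is finitely generated. Thus every simple affine vertex algebra is finitely presented. Furthermore, for $k+h^{\vee}=p/q>0$ we show that generators can be found in conformal weights at most $Cpq$, where $C$ depends only on $\g$. As the main step, we establish a finiteness theorem for the leading coefficients of affine Kazhdan--Lusztig polynomials.
\end{abstract}

\section{Introduction}

Let $\g$ be a finite-dimensional complex simple Lie algebra with dual Coxeter number $h^{\vee}$. To each complex number $k$ one associates the universal affine vertex algebra $V^{k}(\g)$ (see \cite{fz}), which is generated by $\g$ subject to the relations
$$a_{(0)}b=[a,b],\qquad a_{(1)}b=k(a,b){\bf 1},\qquad a_{(n)}b=0\quad (n\ge 2).$$
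It has a unique maximal proper graded ideal $I_{k}$, and $L_{k}(\g)=V^{k}(\g)/I_{k}$ is the simple affine vertex algebra. When $k$ is a nonnegative integer, $L_{k}(\g)$ is obtained by imposing the single further relation
$$e_{\theta}(-1)^{k+1}{\bf 1}=0,$$
where $\theta$ is the highest root. A basic question is whether finitely many relations suffice at every level, that is, whether $I_{k}$ is always finitely generated.

The answer is known to be affirmative in several cases. Gorelik and Kac \cite{gk} determined when $I_{k}=0$. At admissible levels $I_{k}$ is generated by one singular vector, by a theorem of Kac and Wakimoto \cite{kw}, and at the critical level it is generated by the Segal--Sugawara vectors (see \cite{fg}). There remain the non-admissible rational levels $k>-h^{\vee}$. At such levels generators have been found by explicit computation for particular families of pairs $(\g,k)$; see for example \cite{am}, \cite{akmpp}, and the recent work of Jin \cite{jin} on a conjecture of Arakawa and Moreau. To our knowledge, finite generation at these levels has been open in general.

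Two natural approaches fail. First, there is no Hilbert basis theorem for strongly finitely generated vertex operator algebras; we include an example. Second, generators of $I_{k}$ are governed by the edges at one vertex of the Kazhdan--Lusztig graph of an affine Weyl group, but Lusztig \cite{lu} discovered that a vertex of such a graph can have infinitely many neighbors, already in type $\widetilde{B}_{2}$ (cf.\ \cite{wang}).

In this paper, we prove that $I_{k}$ is finitely generated for all $\g$ and all $k$. The proof has two new steps. We show that a minimal coset representative $y$ in an affine Weyl group has only finitely many neighbors $w$ which are minimal coset representatives and satisfy
$$w\le_{LR}y$$
in the two-sided cell preorder. We also show that this inequality holds automatically when $y$ labels $L_{k}(\g)$ and $w$ labels any irreducible subquotient of $V^{k}(\g)$. For $k+h^{\vee}=p/q$, the argument gives a bound $Cpq$ for the conformal weights of the generators, with a constant $C$ that depends only on $\g$ and that we do not compute. As applications, $L_{k}(\g)$-modules are characterized by the vanishing of finitely many fields, and we obtain a similar finiteness result for quantum Drinfeld--Sokolov reductions.

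We rely on two published theories, from which we state exactly what is used. One is the Koszul grading on blocks of the affine category $\mathcal O$ (see \cite{bgs}, \cite{fi}, \cite{svv}). The other is the description of perverse sheaves on affine flag varieties by coherent sheaves, due to Arkhipov, Bezrukavnikov and Mirkovi\'c (see \cite{ab}, \cite{b1}, \cite{bm}).

We note that coherent sheaves were applied to characters at non-admissible levels by Bezrukavnikov, Kac and Krylov \cite{bkk}, and that Shan, Yan and Zhao have related $L_{k}(\g)$ to affine cells and to nilpotent orbits of the dual Lie algebra (see \cite{syz} and the references therein). Our proof of the cell inequality adapts an idea of Ostrik \cite{os}, who compared cells with tensor products of tilting modules.

The plan of the paper is the following: In Section 2, we reduce the problem to the finiteness of a subset of an affine Weyl group. In Section 3, we prove the two results on cells. In Section 4, we prove the main theorem and give the applications and the example.

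\section{Affine vertex algebras and the vacuum block}

In this section, we first describe the block of category $\mathcal O$ that contains $V^{k}(\g)$. We then bound the weights of the generators of $I_{k}$ in terms of Kazhdan--Lusztig polynomials.

Let $\Phi$, $W_{f}$, $P$ and $\rho$ be the root system, the Weyl group, the weight lattice and the half sum of the positive roots of $\g$. Denote by $h$ the Coxeter number and by $r\in\{1,2,3\}$ the lacing number. The invariant form is normalized by $(\theta,\theta)=2$. Let
$$\hg=\g\otimes\C[t,t^{-1}]\oplus\C K\oplus\C d$$
be the affine Kac--Moody algebra, and set $\hat\rho=\rho+h^{\vee}\Lambda_{0}$.

The vertex algebra $V^{k}(\g)$ is a highest weight $\hg$-module of highest weight $k\Lambda_{0}$, on which $\g$ acts locally finitely and $-d$ gives the conformal weight. Its weight spaces are finite-dimensional. Set $\kappa=k+h^{\vee}$. If $\kappa\ne0$, then by the Sugawara construction the ideals of $V^{k}(\g)$ are exactly its $\hg$-submodules.

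In this section and the next we assume that
$$\kappa=p/q,\quad\mbox{where $p$ and $q$ are coprime positive integers.}$$
For $\alpha\in\Phi$, define a positive integer $m_{\alpha}$ by $\frac{2\kappa}{(\alpha,\alpha)}\Z\cap\Z=m_{\alpha}\Z$. Explicitly,
\begin{equation}\label{em}
m_{\alpha}=p\ \mbox{ for $\alpha$ long},\qquad
m_{\alpha}=rp/\gcd(q,r)\ \mbox{ for $\alpha$ short}.
\end{equation}

Let $W$ be the integral Weyl group of $k\Lambda_{0}$. It acts faithfully on the finite parts of the weights of level $\kappa$, as the group generated by the reflections in the hyperplanes
$$\langle\xi,\alpha^{\vee}\rangle=nm_{\alpha}\qquad(\alpha\in\Phi,\ n\in\Z).$$
Thus $W$ is an irreducible affine Weyl group with special subgroup $W_{f}$. It is generated by $W_{f}$ and the translations by the vectors $m_{\alpha}\alpha$, so that it preserves $P$. Its set $S$ of simple reflections is given by the walls of the alcove containing the small positive multiples of $\rho$. This set consists of the simple reflections of $W_{f}$ and one more reflection $s_{0}$. We write $\fW$ for the set of elements $x$ that are shortest in $W_{f}x$.

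Let $\nu$ be the unique point of $W\rho$ in the closure of this alcove. Its stabilizer is a finite parabolic subgroup $W_{J}$ with $J\subset S$. Set
$$D=\{x\in W\;|\; x\mbox{ is longest in }xW_{J}\},$$
and let $y_{0}$ be the element of $D$ such that $y_{0}\nu=\rho$. With the dot action $x\cdot\Lambda=x(\Lambda+\hat\rho)-\hat\rho$, set $\lambda=y_{0}^{-1}\cdot k\Lambda_{0}$. Then $\lambda+\hat\rho$ has finite part $\nu$ and is nonnegative on all positive integral coroots.

The module $V^{k}(\g)$ lies in the block $\mathcal O_{\lambda}$ whose irreducible objects are the highest weight modules $L(x\cdot\lambda)$ for $x\in D$ (see \cite{kk}, \cite{fi}), and we have $L_{k}(\g)=L(y_{0}\cdot\lambda)$. For $x\in W$, set
\begin{equation}\label{edelta}
\Delta(x)=\frac{|x\nu|^{2}-|\rho|^{2}}{2\kappa}.
\end{equation}

We shall need the following elementary facts:

\begin{lem}\label{lbasic}
{\rm (a)} For $x\in W$, we have $(x\cdot\lambda)(d)=-\Delta(x)$.

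{\rm (b)} If $z\le y_{0}$ in the Bruhat order, then $|z\nu|\le|\rho|$.

{\rm (c)} If $L(x\cdot\lambda)$ is a subquotient of $V^{k}(\g)$, then $x\in\fW$. In particular, $y_{0}\in\fW$.
\end{lem}

\begin{proof}
The squared length of $x(\lambda+\hat\rho)$ is $|x\nu|^{2}+2\kappa(x\cdot\lambda)(d)$. It is independent of $x$, and it equals $|\rho|^{2}$ for $x=y_{0}$. This proves (a).

As $\lambda+\hat\rho$ is dominant, for $z\le y_{0}$ the difference $z\cdot\lambda-y_{0}\cdot\lambda$ is a sum of positive roots. Hence $\Delta(z)\le\Delta(y_{0})=0$, which is (b).

In the situation of (c), $\g$ acts locally finitely on $L(x\cdot\lambda)$, so that $\langle x(\lambda+\hat\rho),\alpha^{\vee}\rangle>0$ for every simple root $\alpha$ of $\g$. By dominance, $x^{-1}\alpha$ is a positive root. Thus $s_{\alpha}x>x$ for every such $\alpha$, and $x\in\fW$.
\end{proof}

Let $P_{x,z}$ be the Kazhdan--Lusztig polynomials of $(W,S)$ (see \cite{kl1}). For $x<z$, denote by $\mu(x,z)=\mu(z,x)$ the coefficient of $P_{x,z}$ in degree $(\ell(z)-\ell(x)-1)/2$. We set $\mu(x,z)=0$ if $x$ and $z$ are equal or incomparable.

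Since $\lambda$ is dominant, each $L(x\cdot\lambda)$ with $x\in D$ has a projective cover $Q(x)$ in $\mathcal O_{\lambda}$, and
$$\dim\Hom(Q(x),M)=[M:L(x\cdot\lambda)]$$
for every module $M$ in $\mathcal O_{\lambda}$ with finite-dimensional weight spaces. The following result is contained in \cite{fi} and \cite{svv} (cf.\ \cite{bgs}):

\begin{thm}\label{tkoszul}
Let $v\in D$. Set
$$Q_{v}=\bigoplus_{x\in D,\ x\le v}Q(x),\qquad B=\End(Q_{v}),$$
and let $e_{x}\in B$ be the projection onto $Q(x)$. Then $B$ is finite-dimensional and has a grading $B=\bigoplus_{i\ge0}B_{i}$ such that $B_{0}=\bigoplus_{x}\C e_{x}$, the algebra $B$ is generated by $B_{0}$ and $B_{1}$, and
$$\dim e_{x}B_{1}e_{z}=\mu(x,z).$$
\end{thm}

Indeed, by Fiebig's equivalence of blocks one may replace $\lambda$ with an integral dominant weight having the same Coxeter system and the same stabilizer. Then $B$ is the Ext-algebra of the intersection complexes of the Schubert varieties labeled by $x\le v$ in the partial affine flag variety of type $J$, and this algebra is Koszul (see Section 3 of \cite{svv}).

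Now set
\begin{equation}\label{esigma}
\Sigma=\{w\in\fW\cap D\;|\;\mu(y_{0},w)\ne0\}.
\end{equation}
A module of infinite length need not be generated by lifts of its irreducible quotients. For this reason the next proof goes through the finite-dimensional algebras $B$.

\begin{prop}\label{preduction}
Suppose that $n$ is a nonnegative number such that $\Delta(w)\le n$ for all $w\in\Sigma$. Then $I_{k}$ is generated by its homogeneous elements of conformal weight at most $n$.
\end{prop}

\begin{proof}
Let $I'$ be the submodule generated by these elements, and assume that $I_{k}/I'\ne0$. This quotient has an irreducible subquotient $L(x\cdot\lambda)$ with $x\in D$. Choose $v\in D$ such that $v\ge x$ and $v\ge y_{0}$, and consider the exact functor $\pi=\Hom(Q_{v},-)$ with values in right $B$-modules.

The $B$-module $\pi(I_{k}/I')$ is nonzero and finite-dimensional, so that it has an irreducible quotient. The latter is the one-dimensional module $S_{w}$ on which $e_{w}$ acts as $1$, for some $w\in D$ with $w\le v$. Then $L(w\cdot\lambda)$ is a subquotient of $I_{k}/I'$. By Lemma \ref{lbasic}(c) we have $w\in\fW$. As $I_{k}/I'$ vanishes in conformal weights at most $n$, Lemma \ref{lbasic}(a) gives
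\begin{equation}\label{elarge}
\Delta(w)>n.
\end{equation}

On the other hand, the highest weight module $V^{k}(\g)$ is a quotient of $Q(y_{0})$. Hence $\pi(V^{k}(\g))$ is a quotient of $e_{y_{0}}B$. By Theorem \ref{tkoszul}, the unique maximal submodule of $e_{y_{0}}B$ is
$$\bigoplus_{i\ge1}e_{y_{0}}B_{i}=e_{y_{0}}B_{1}B.$$
Since $\pi(L_{k}(\g))$ is one-dimensional, the image of this submodule is $\pi(I_{k})$. Consequently, $S_{w}$ is a quotient of $e_{y_{0}}B_{1}B$, which forces $e_{y_{0}}B_{1}e_{w}\ne0$. Thus $\mu(y_{0},w)\ne0$ and $w\in\Sigma$, contradicting (\ref{elarge}).
\end{proof}

\section{Cells and leading coefficients}

In this section we show that $\Sigma$ is finite. We first prove that all of $\fW\cap D$ lies below $y_{0}$ in the cell preorder, and we then prove a general finiteness theorem for neighbors lying below a given element.

For $x\in W$, set
$$C_{x}=\sum_{z\le x}P_{z,x}(1)z\in\Q[W].$$
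Recall from \cite{kl1} that these elements form a basis, that $sC_{x}=C_{x}$ if $s\in S$ and $sx<x$, and that $C_{x}s=C_{x}$ if $xs<x$. We use the preorders $\le_{R}$ and $\le_{LR}$ of \cite{kl1}, for which the identity is the largest element. Thus $x\le_{R}y$ implies $x\le_{LR}y$, and
\begin{equation}\label{eright}
C_{y}\Q[W]\subset\mathrm{span}\{C_{x}\;|\;x\le_{R}y\}.
\end{equation}

The special position of the vacuum module comes from the Weyl denominator:

\begin{prop}\label{ptop}
For every $w\in\fW\cap D$, we have $w\le_{R}y_{0}$.
\end{prop}

\begin{proof}
Set
$$\varepsilon=\sum_{u\in W_{f}}(-1)^{\ell(u)}u,\qquad
\eta=\frac{1}{|W_{J}|}\sum_{u\in W_{J}}u.$$
If $x\notin\fW$, then $sC_{x}=C_{x}$ for some simple reflection $s\in W_{f}$, so that $\varepsilon C_{x}=0$. The elements $\varepsilon C_{x}$ for $x\in\fW$ are linearly independent, being unitriangular with respect to the elements $\varepsilon x$ for $x\in\fW$. In view of (\ref{eright}), it suffices to prove
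\begin{equation}\label{egoal}
\varepsilon C_{w}\in\varepsilon C_{y_{0}}\Q[W].
\end{equation}

For $x\in D$ we have $C_{x}\in\Q[W]\eta$. Let $\Omega=W\nu\subset P$. We identify the left $W$-module $\Q[W]\eta$ with the span $\Q[\Omega]$ of the elements $e^{\xi}$ $(\xi\in\Omega)$ in the group algebra $\Q[P]$, by sending $z\eta$ to $e^{z\nu}$. Then
$$\varepsilon C_{y_{0}}=\sum_{z\le y_{0}}P_{z,y_{0}}(1)\,\varepsilon e^{z\nu}.$$
If $\varepsilon e^{z\nu}\ne0$, then $z\nu$ is $W_{f}$-conjugate to $\rho+\xi$ for a dominant integral weight $\xi$. For $z\le y_{0}$, Lemma \ref{lbasic}(b) forces $\xi=0$. As $\varepsilon C_{y_{0}}\ne0$, we get
$$\varepsilon C_{y_{0}}=c\,\varepsilon e^{\rho}\qquad\mbox{with }c\ne0.$$
Every $W_{f}$-antiinvariant element of $\Q[P]$ is the product of the Weyl denominator $\varepsilon e^{\rho}$ with a $W_{f}$-invariant element. Hence there exists $\chi\in\Q[P]^{W_{f}}$ such that
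$$\varepsilon C_{w}=\chi\,(\varepsilon C_{y_{0}})\quad\mbox{in }\Q[P].$$

Multiplication by $\chi$ commutes with $W_{f}$ and with translations, and therefore with the action of $W$ on $\Q[P]$. The projection $\mathrm{pr}:\Q[P]\to\Q[\Omega]$ along the other orbits also commutes with $W$. Thus $f\mapsto\mathrm{pr}(\chi f)$ is an endomorphism of the left $W$-module $\Q[W]\eta$, and it takes $\varepsilon C_{y_{0}}$ to $\varepsilon C_{w}$. Since $\eta$ is an idempotent, every such endomorphism is the right multiplication by an element of $\eta\Q[W]\eta$. This proves (\ref{egoal}).
\end{proof}

Next, we recall the geometric results that we need. Choose a simple group of adjoint type whose affine Weyl group and finite Weyl group are $W$ and $W_{f}$. In the category of Iwahori-equivariant perverse sheaves on its affine flag variety there are simple objects $\mathrm{IC}_{x}$ for $x\in W$, and
\begin{equation}\label{eext}
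\dim\Ext^{1}(\mathrm{IC}_{x},\mathrm{IC}_{z})=\mu(x,z)
\end{equation}
(see \cite{kl2}, \cite{bgs}). The {\em antispherical category} is the Serre quotient by the simple objects whose labels are not shortest in their $W_{f}$-cosets. We identify the coefficient field with $\C$.

Let $G$ be the Langlands dual group and let $\cN$ be its nilpotent cone. For a $G$-orbit $O\subset\cN$, write
$$U_{O}=\cN\setminus(\overline{O}\setminus O),$$
and let $i:O\to U_{O}$ be the closed embedding. The noncommutative Springer resolution of \cite{bm} is an associative $\C[\cN]$-algebra $A$, finite as a $\C[\cN]$-module, with a compatible rational action of $G$. For a $G$-stable open subset $U\subset\cN$, denote by $\cD(U)$ the bounded derived category of $G$-equivariant coherent $A|_{U}$-modules. Let $\cP\subset\cD(\cN)$ be the heart of the perverse $t$-structure of middle perversity (see \cite{arb} and Section 6.2 of \cite{bm}). Restriction to $U$ is $t$-exact.

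In the following theorem, the equivalence is Theorem 1 of \cite{ab} combined with Section 6.2 of \cite{bm}. Parts (a) and (b) are the standard properties of minimal extensions (see Section 4 of \cite{arb} and Section 6.2 of \cite{bm}). Part (c) is the compatibility of cells with supports (see \cite{b1}, \cite{bm} and Section 11 of \cite{b2}).

\begin{thm}\label{tcoherent}
The antispherical category is equivalent to $\cP$. Denote by $\cL_{w}$ the simple object of $\cP$ corresponding to $\mathrm{IC}_{w}$ for $w\in\fW$.

{\rm (a)} The support of $\cL_{w}$ is the closure of an orbit $O=O_{w}$, and
$$\cL_{w}|_{U_{O}}\simeq i_{*}E_{w}[n_{O}],$$
where $E_{w}$ is an irreducible equivariant coherent $A|_{O}$-module and the integer $n_{O}$ depends only on $O$. The orbit $O_{w}$ and the isomorphism class of $E_{w}$ determine $w$.

{\rm (b)} For any orbit $O$, the restriction functor to $\cD(U_{O})$ is fully faithful on the objects of $\cP$ that have no nonzero subobject or quotient supported on $\overline{O}\setminus O$.

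{\rm (c)} If $w\le_{LR}y$ with $w,y\in\fW$, then $O_{w}\subset\overline{O}_{y}$.
\end{thm}

An orbit may carry infinitely many irreducible equivariant modules. However, a fixed complex detects only finitely many of them in each degree:

\begin{lem}\label{lfinite}
Let $F$ be an object of $\cD(\cN)$, let $O$ be an orbit, and let $n\in\Z$. Then, up to isomorphism, there are only finitely many irreducible equivariant coherent $A|_{O}$-modules $E$ such that
\begin{equation}\label{ehom}
\Hom_{\cD(U_{O})}(F|_{U_{O}},i_{*}E[n])\ne0.
\end{equation}
\end{lem}

\begin{proof}
Fix $e\in O$. Let $H$ be its stabilizer, let $R$ be a Levi subgroup of $H$, and let $\fu$ be the Lie algebra of the unipotent radical of $H$. Denote by $A_{e}$ the fiber of $A$ at $e$, which is a finite-dimensional algebra with an action of $H$. Taking fibers identifies equivariant coherent $A|_{O}$-modules with finite-dimensional $(A_{e},H)$-modules, that is, $A_{e}$-modules with a compatible rational action of $H$.

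As $\cN$ is affine and $G$ is reductive, the modules $A\otimes M$, with $M$ a finite-dimensional $G$-module, are projective equivariant $A$-modules. Every finitely generated equivariant $A$-module is a quotient of one of them. Thus $F$ is represented by a complex which is bounded above and has terms $A\otimes M^{a}$ with $M^{a}$ finite-dimensional. Set
$$T=\bigoplus_{b=0}^{\dim\fu}\Lambda^{b}\fu\otimes M^{b-n}.$$
This is a finite-dimensional $R$-module that does not depend on $E$.

Assume (\ref{ehom}). By adjunction, its left side is the space of morphisms from $F$ to $R\Gamma(O,E)[n]$ in the derived category of equivariant $A$-modules. Computing this space with the chosen projective complex, we see that
$$\Hom_{G}(M^{b-n},H^{b}(O,E))\ne0\qquad\mbox{for some }b\ge0.$$
Since $G$ and $R$ are linearly reductive, Shapiro's lemma and the Hochschild--Serre spectral sequence give
$$\Hom_{G}(M,H^{b}(O,E))\simeq H^{b}(H,M^{*}\otimes E_{e})
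\simeq H^{b}(\fu,M^{*}\otimes E_{e})^{R}.$$
The last space is a subquotient of $\Hom_{R}(\Lambda^{b}\fu\otimes M,E_{e})$. Therefore,
\begin{equation}\label{etype}
\Hom_{R}(T,E_{e})\ne0.
\end{equation}

Now choose an irreducible $R$-submodule $X$ of the nonzero space $(E_{e})^{\fu}$. Then $X$ is stable under $H$, and the action map
$$A_{e}\otimes X\longrightarrow E_{e}$$
is a nonzero homomorphism of $(A_{e},H)$-modules. It is onto because $E_{e}$ is irreducible. From (\ref{etype}) we get $\Hom_{R}(T,A_{e}\otimes X)\ne0$, so that $X$ occurs in the finite-dimensional $R$-module $A_{e}^{*}\otimes T$. There are finitely many such $X$ up to isomorphism. For each of them, the finite-dimensional module $A_{e}\otimes X$ has finitely many irreducible quotients up to isomorphism. The lemma follows.
\end{proof}

We can now prove the finiteness theorem. It applies to any irreducible affine Weyl group.

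\begin{thm}\label{tfinite}
For every $y\in\fW$, the set
$$\{w\in\fW\;|\;w\le_{LR}y,\ \mu(y,w)\ne0\}$$
is finite.
\end{thm}

\begin{proof}
Let $w$ belong to this set. By (\ref{eext}) there is a nonsplit extension of $\mathrm{IC}_{y}$ by $\mathrm{IC}_{w}$. A Serre quotient functor is fully faithful on objects none of whose composition factors is killed, so that the extension remains nonsplit in the antispherical category. We obtain a nonsplit exact sequence in $\cP$:
\begin{equation}\label{eseq}
0\longrightarrow\cL_{w}\longrightarrow F\stackrel{\phi}{\longrightarrow}\cL_{y}\longrightarrow0.
\end{equation}

Set $O=O_{w}$. By Theorem \ref{tcoherent}(c), the supports of both $\cL_{w}$ and $\cL_{y}$ contain $O$. Hence neither $F$ nor $\cL_{y}$ has a nonzero subobject or quotient supported on $\overline{O}\setminus O$.

Suppose that the class of (\ref{eseq}) restricts to zero on $U_{O}$. Then $\phi|_{U_{O}}$ has a section. By Theorem \ref{tcoherent}(b), this section is the restriction of a morphism $\sigma:\cL_{y}\to F$, and $\phi\sigma=1$ because this equality holds on $U_{O}$. This contradicts the fact that (\ref{eseq}) does not split. Consequently,
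$$\Hom_{\cD(U_{O})}(\cL_{y}|_{U_{O}},\,i_{*}E_{w}[n_{O}+1])\ne0.$$
There are finitely many orbits $O$, and for each of them Lemma \ref{lfinite} leaves finitely many possibilities for $E_{w}$. As the pair $(O_{w},E_{w})$ determines $w$, the proof is complete.
\end{proof}

Since $y_{0}\in\fW$, combining Proposition \ref{ptop} with Theorem \ref{tfinite} we obtain:

\begin{coro}\label{csigma}
The set $\Sigma$ defined in (\ref{esigma}) is finite.
\end{coro}

\section{Finite generation of the maximal ideal}

In this section we return to an arbitrary level. We prove the main theorem and draw two consequences, and we then show by an example that ideals of strongly finitely generated vertex operator algebras need not be finitely generated.

\begin{thm}\label{tmain}
Let $\g$ be a finite-dimensional complex simple Lie algebra. For every $k\in\C$, the maximal proper graded ideal $I_{k}$ of $V^{k}(\g)$ is finitely generated, so that $L_{k}(\g)$ is a finitely presented vertex algebra. Furthermore, there is a constant $C$, depending only on $\g$, such that if $k+h^{\vee}=p/q$ with $p,q$ coprime positive integers, then $I_{k}$ is generated in conformal weights at most $Cpq$.
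\end{thm}

\begin{proof}
If $\kappa\notin\Q_{\ge0}$, then $I_{k}=0$ by \cite{gk}. If $\kappa=0$, then $I_{k}$ is generated by the elements of positive weight in the Feigin--Frenkel center (see \cite{fg}). This center is generated as a differential algebra by $\mathrm{rank}\,\g$ homogeneous vectors. As ideals are stable under the translation operator, these vectors generate $I_{k}$.

Let $\kappa=p/q>0$. By Corollary \ref{csigma}, $\Delta$ is bounded on $\Sigma$. By Proposition \ref{preduction}, $I_{k}$ is then generated by a finite-dimensional subspace. This proves the first assertion.

For the second assertion, in view of (\ref{edelta}) and Proposition \ref{preduction}, it suffices to find $C$ such that
\begin{equation}\label{ebound}
|w\nu|^{2}\le2Cp^{2}\qquad\mbox{for all }w\in\Sigma.
\end{equation}
By (\ref{em}), the affine reflection group $W$, and hence $\nu$, $y_{0}$ and $\Sigma$, depend only on $p$ and $\gcd(q,r)$. Thus the levels with $p<h$ give only finitely many vectors $w\nu$ altogether, and (\ref{ebound}) holds for them when $C$ is large.

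Assume $p\ge h$. For every positive root $\alpha$ we have $0<\langle\rho,\alpha^{\vee}\rangle\le h-1<m_{\alpha}$. Hence $\nu=\rho$, $J=\emptyset$ and $y_{0}=1$. By \cite{kl1}, $\mu(1,w)\ne0$ only for $w\in S$, so that $\Sigma\subset\{s_{0}\}$. We have $s_{0}\rho=s_{\alpha}\rho+m_{\alpha}\alpha$ for some root $\alpha$, and therefore
$$|s_{0}\rho|\le|\rho|+\sqrt{2}\,rp\le(|\rho|+\sqrt{2}\,r)p.$$
This proves (\ref{ebound}).
\end{proof}

Recall that $V^{k}(\g)$-modules are the same as restricted modules of level $k$ for $[\hg,\hg]$. The vectors whose fields vanish on a given module form an ideal. Thus we have the following extension of the integrability criterion $e_{\theta}(z)^{k+1}=0$ to all levels:

\begin{coro}
For every $k\in\C$, there exist $a^{1},\dots,a^{m}\in V^{k}(\g)$ such that a restricted module $M$ of level $k$ is an $L_{k}(\g)$-module if and only if $Y_{M}(a^{j},z)=0$ for $1\le j\le m$.
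\end{coro}

Let $f\in\g$ be nilpotent, let $H_{f}$ be the corresponding quantum Drinfeld--Sokolov reduction, and let $\mathcal W^{k}(\g,f)=H_{f}(V^{k}(\g))$ be the universal $W$-algebra. We also have:

\begin{coro}
Let $k\ne-h^{\vee}$. Then $H_{f}(L_{k}(\g))$ is the quotient of $\mathcal W^{k}(\g,f)$ by a finitely generated ideal. In particular, if $f$ is a minimal nilpotent element and $k$ is not a nonnegative integer, then the maximal ideal of $\mathcal W^{k}(\g,f)$ is finitely generated.
\end{coro}

\begin{proof}
By Section 4 of \cite{a2}, the functor $H_{f}$ is exact on the Kazhdan--Lusztig category of level $k$, and it takes finitely generated objects to finitely generated $\mathcal W^{k}(\g,f)$-modules. Thus
$$H_{f}(L_{k}(\g))=\mathcal W^{k}(\g,f)/H_{f}(I_{k}),$$
and $H_{f}(I_{k})$ is finitely generated by Theorem \ref{tmain}. Under the additional assumptions, $H_{f}(L_{k}(\g))$ is nonzero and simple by \cite{a1}.
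\end{proof}

Finally, we show that Theorem \ref{tmain} is not an instance of a Hilbert basis theorem.

\begin{example}
Consider the Lie algebra spanned by the Virasoro algebra and by mutually commuting elements $a(n),b(n)$ for $n\in\Z$, together with a central element $1$, where
$$[L(m),a(n)]=-na(m+n)+m(m+1)\delta_{m+n,0},\qquad [L(m),b(n)]=-nb(m+n).$$
Its vacuum module $V$, at any central charge, is a vertex operator algebra with $V_{0}=\C{\bf 1}$. It is freely generated by the conformal vector and by two vectors $a,b$ of weight one. Write $\partial=L(-1)$, and let $\mathcal C$ be the commutative vertex subalgebra generated by $a$ and $b$. By the Poincar\'e--Birkhoff--Witt theorem we have $V=\mathcal U\otimes\mathcal C$, where $\mathcal U$ is the enveloping algebra of the span of the $L(m)$ with $m\le-2$.

The operators $L(m)$ for $m\ge-1$ act on $\mathcal C$ by derivations. If $\mathfrak a$ is an ideal of $\mathcal C$ stable under them, then $\mathcal U\otimes\mathfrak a$ is stable under all $L(n)$, $a(n)$ and $b(n)$, so that it is an ideal of $V$.

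Define $b_{0}=b$ and $b_{n+1}=\partial b_{n}-(n+1)ab_{n}$. As $L(1)a=2\cdot{\bf 1}$, induction shows that $b_{n}$ is a primary vector of weight $n+1$. The algebra $\mathcal C$ is the polynomial algebra in the $\partial^{j}a$ and the $b_{n}$. Let $\nabla$ be the derivation of $\C[b_{0},b_{1},\dots]$ with $\nabla b_{n}=b_{n+1}$. An element $g$ of weight $s$ in this subalgebra is primary and satisfies $\partial g=\nabla g+sag$. Hence the ideal $\mathfrak a_{N}$ of $\mathcal C$ generated by
$$\nabla^{j}(b_{n}^{2})\qquad(j\ge0,\ 0\le n\le N)$$
is stable under $L(m)$ for all $m\ge-1$.

Identify quadratic forms in the $b_{n}$ with symmetric polynomials in two variables by $b_{i}b_{j}\mapsto(u^{i}v^{j}+u^{j}v^{i})/2$. Then $\nabla^{j}(b_{n}^{2})$ corresponds to $(u+v)^{j}(uv)^{n}$, and these polynomials are linearly independent. It follows that $b_{N+1}^{2}\notin\mathfrak a_{N}$. Therefore, the ideals $\mathcal U\otimes\mathfrak a_{N}$ of $V$ form a strictly increasing chain, and their union is not finitely generated.
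\end{example}

The quotient of $V$ by this union is not simple. Our method uses the Weyl group in an essential way, and it does not decide whether every simple, strongly finitely generated vertex operator algebra is finitely presented.

\end{document}
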